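# Karlin's conjecture in high order, and the growth of the Landau–Kolmogorov constants on the half-line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Karlin's conjecture on the Landau–Kolmogorov problem on a finite interval for all sufficiently large orders n, for every intermediate derivative and every interval length. We also determine the sharp constants on the half-line up to absolute factors, for all n and k.

## 1. Introduction

Let 1 ≤ k < n, and put j = n−k and p = min(k,j). Norms without a subscript are uniform norms (total variation for measures). For 0 < ℓ ≤ ∞, let $W_\ell$ be the set of real functions on [0,ℓ] with $f^{(n-1)}$ Lipschitz, ‖f‖ ≤ 1 and $\|f^{(n)}\|\le1$. Put
$$M(\ell)=\sup_{f\in W_\ell}|f^{(k)}(0)|,\qquad \ell_n=(2^{2n-1}n!)^{1/n}.$$
Note that ℓₙ ≥ n and ℓₙ/n → 4/e.

**The finite interval.** The value M(ℓ) is attained by a Zolotarev polynomial or perfect spline. Karlin [Ka] conjectured that $\|f^{(k)}\|\le M(\ell)$ for every $f\in W_\ell$, so that this function solves the Landau–Kolmogorov problem.

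The conjecture is known for n ≤ 4 (Landau, Chui–Smith, Sato, Zvyagintsev–Lepin, Zvyagintsev, Naidenov) and for ℓ = ℓₙ (Eriksson); see [Sh]. The strongest results I know are due to Shadrin [Sh, Theorems 1.3–1.5], who proved it:

- for all n and k when ℓ ≤ ℓₙ;
- for all n and ℓ when k = 1, 2;
- for all ℓ and certain further pairs (n,k) with n ≤ 11.

**Theorem 1.** There is an absolute n₀ such that Karlin's conjecture holds for all n ≥ n₀, all 1 ≤ k < n and all ℓ > 0.

The proof uses compactness and gives no numerical value of n₀. The finitely many orders 5 ≤ n < n₀ are not settled here.

**The half-line.** The number $C_{n,k}=M(\infty)$ is the best constant in $\|f^{(k)}\|\le C_{n,k}\|f\|^{1-k/n}\|f^{(n)}\|^{k/n}$ on [0,∞). The quantities M(ℓ) also govern the best possible accuracy of causal differentiators [SH].

Schoenberg and Cavaretta [SC] characterized $C_{n,k}$ implicitly. The general estimates available are Matorin's upper bound $T_n^{(k)}(1)/(T_n^{(n)}(1))^{k/n}$ [Ma], where Tₙ is the Chebyshev polynomial, and Stechkin's lower bound [St], which is $(n/p)^p$ up to a power of p. These differ exponentially: for n = 2k they are roughly $3.375^k$ and $2^k$. Shadrin singles out the weak lower bound as the main obstacle to Karlin's conjecture.

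Define
$$\Lambda(s)=\int_0^s\log\cot\frac{\pi u}{2}\,du,\qquad E(z)=e^{n\Lambda(z/n)}=E(n-z).$$

**Theorem 2.** With absolute implied constants, for all 1 ≤ k < n,
$$C_{n,k}\asymp\Big(\frac1{\sqrt{n-k}}+\frac{n-k}{n}\Big)E(k).$$
Moreover, as n → ∞ with k, respectively j, fixed,
$$C_{n,k}\sim\frac{(4n/\pi)^k}{(2k-1)!!},\qquad C_{n,n-j}\sim\frac{(2n/\pi)^j}{j!}.$$

For example, $C_{n,1}\sim4n/\pi$ and $C_{2k,k}\asymp e^{4Gk/\pi}$, where G is Catalan's constant and $e^{4G/\pi}\approx3.21$. Kalyabin [Kl] found a product of cotangents with the same exponential growth in the analogous problem with L² norms.

**Read-outs.** Seeber [Se] removes the bias of a differentiator by changing its outputs. Its states are divided differences. Every derivative is read out from these same states by a linear combination, dictated by the Newton polynomials, that is exact on polynomials.

A similar read-out exists with dilations in place of shifts. Write $(z)_m=z(z-1)\cdots(z-m+1)$. For states $x_m=\int t^mf^{(m)}d\omega$, the read-out $\sum_{m=k}^{n-1}(-1)^{m-k}x_m/(m-k)!$ sends $t^z$ to
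$$\frac{(-1)^{j-1}}{(j-1)!}\,\frac{(z)_n}{z-k}\int t^z\,d\omega .$$
So changing the derivative that is read out amounts to moving the divisor z−k. Lemma 3 moves it to a complex position, for an arbitrary differentiator, including the unknown optimal one. Theorem 2 follows by choosing the states well.

**Conventions.** The symbols ≲, ≍ and c > 0 involve absolute constants. The proof of Theorem 2, in Section 4, is independent of Section 3. It gives
$$M(\ell)\ge C_{n,k}\gtrsim p^{-1/2}E(k)\ge p^{-1/2}(n/2p)^p.\tag{1}$$

## 2. Reading out a derivative of complex order

Let ℓ < ∞ and $f\in W_\ell$. For Re z < 0 put
$$P_f(z)=(z)_n\int_0^\ell f(t)t^{-z-1}dt .$$
Taylor expansion at 0 continues $P_f$ analytically to Re z < n, with
$$P_f(m)=(-1)^{n-m}(n-m-1)!\,f^{(m)}(0)\qquad(0\le m<n).\tag{2}$$

**Lemma 3.** Let ε ∈ {0,1}. Suppose that a measure μ and an integrable function K on [0,ℓ] satisfy
$$\int g\,d\mu+\int Kg^{(n)}=\varepsilon g^{(k)}(0)$$
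whenever $g^{(n-1)}$ is Lipschitz. Put $\hat\mu(z)=\int t^zd\mu$. Then, for $f\in W_\ell$ and 0 < Re z < n,
$$\Big|\frac{P_f(z)\hat\mu(z)}{(z)_n}+\frac{\varepsilon f^{(k)}(0)}{z-k}\Big|\le\frac{\|\mu\|}{\operatorname{Re}z}+\frac{\|K\|_1}{n-\operatorname{Re}z}.$$
At integers the left side is understood by continuity.

*Proof.* Let z be a non-integer. Write $f=\sum_{m<n}a_mt^m+r(t)$, where r is the Taylor remainder, and put
$$g(t)=\sum_{m<n}\frac{a_mt^m}{z-m}-\int_0^1r(ts)s^{-z-1}ds .$$
Then $g^{(k)}(0)=f^{(k)}(0)/(z-k)$ and $|g^{(n)}|\le1/(n-\operatorname{Re}z)$. Also
$$g(t)+\frac{P_f(z)}{(z)_n}t^z=t^z\int_t^\ell f(s)s^{-z-1}ds,$$
and the right side has modulus at most 1/Re z. Apply the hypothesis to g. ∎

We use the lemma twice.

**The Chebyshev formula.** Let βₘ have the Beta(m+½, m+½) distribution. Rodrigues' formula gives
$$\frac1\pi\int_0^\pi g\big(\ell_n\cos^2\tfrac\theta2\big)\cos m\theta\,d\theta=\frac{(\ell_n/4)^m}{m!}\,\mathbb E\,g^{(m)}(\ell_n\beta_m).\tag{3}$$
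For m = n the factor on the right is ½. This is a formula with ε = 0, ‖μ‖ ≤ 1 and ‖K‖₁ = ½, and
$$\frac{\hat\mu(z)}{(z)_n}=\tfrac12\mathbb E(\ell_n\beta_n)^{z-n}=\frac1{D(z)},\qquad D(z)=\sqrt\pi\,\ell_n^{-z}\frac{\Gamma(z+n+1)}{\Gamma(z+\frac12)}.$$
Hence, for ℓ ≥ ℓₙ,
$$|P_f(z)|\le\Big(\frac1{\operatorname{Re}z}+\frac1{n-\operatorname{Re}z}\Big)|D(z)|.\tag{4}$$

**The optimal formula.** Write M = M(ℓ). By Hahn–Banach, $g^{(k)}(0)=\int g\,d\mu+\int g^{(n)}d\nu$ on Cⁿ[0,ℓ], for real measures with ‖μ‖+‖ν‖ ≤ M. Taylor's formula shows that ν has the density
$$K(t)=-\int\frac{(s-t)_+^{n-1}}{(n-1)!}\,d\mu(s),$$
and that the hypothesis of Lemma 3 holds with ε = 1. From now on μ and K denote this pair.

Since $\hat\mu(m)=0$ for 0 < m < n with m ≠ k, the function $H(z)=(z-k)\hat\mu(z)/(z)_n$ is analytic for Re z > 0. The lemma gives
$$|P_f(z)H(z)+f^{(k)}(0)|\le\frac{M|z-k|}{\min(\operatorname{Re}z,\,n-\operatorname{Re}z)}.\tag{5}$$

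## 3. Proof of Theorem 1

Suppose there are counterexamples with n → ∞. By Shadrin's theorem, ℓ > ℓₙ. After a reflection we have $f\in W_\ell$ and 0 < x ≤ ℓ/2 such that $F=f^{(k)}$ satisfies
$$|F(x)|=\|F\|>M,\qquad F'(x)=0\ \text{ if }j\ge2 .$$
Passing to a subsequence, we are in one of three cases.

### Case A: k ≤ n^{1/3}

Put λ = 1−x/ℓ. The function g(t) = f(x+λt) lies in $W_\ell$, and $P_g(k+1)=0$. At z = k+1, (5) gives $\lambda^k|F(x)|\le M/(k+1)$. This extends a Schur-type inequality for polynomials in [Sh].

Thus $\lambda^k<\frac12$, so x > ℓ/(2k) ≥ b, where b = n/(8k). The Taylor polynomial of f at x of degree n−1 is bounded by 1+bⁿ/n! ≤ 2 on [x−b, x+b]. V. Markov's inequality $|Q^{(k)}(0)|\le n^k\|Q\|_{[-1,1]}$, valid for deg Q ≤ n, gives $|F(x)|\le2(8k)^k$. For large n this contradicts (1).

### Case B: k > n^{1/3} and j → ∞

Here p → ∞ and j ≤ p³. Throughout this case, z = k+w.

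**Step 1: a majorant for $P_f$.** Put
$$\delta=\log\frac{4D(k)}{p\,(j-1)!\,M},\qquad \Phi(s)=(1+s)\log(1+s)-(1-s)\log(1-s)-s\log4s .$$
Stirling's formula gives
$$D(k)/(j-1)!\asymp j^{1/2}n^{j/2n}e^{n\Phi(k/n)}\lesssim je^{n\Phi(k/n)}.$$
The function Φ−Λ vanishes at 0 and 1. By the partial fraction expansion of the tangent,
$$(\Phi-\Lambda)'(s)=\log\Big(\frac e\pi\sum_{m=1,3,5,\dots}\frac{1-s^2}{m^2-s^2}\Big).$$
The sum lies in [1, π²/8], so |(Φ−Λ)′| ≤ log(π/e) < 0.1448. With (1), we obtain δ ≤ 0.145p for large n.

Choose $Z\in W_\ell$ with $Z^{(k)}(0)=M$. In the disc |w| < 0.49p, the right side of (5) is at most 49M/51. So in this disc $P_Z$ has no zeros, and $|P_f|\le50|P_Z|$. By (4),
$$d(w)=\log\frac{4|D(z)|}{p|P_Z(z)|}$$
is positive and harmonic there, with d(0) = δ. Harnack's inequality gives
$$d(w)\ge\delta-\frac{2\delta|w|}{0.49p}\ge\delta-0.6|w|.$$

Define
$$\Omega(w)=(j-1)!\,M\,\frac{|D(z)|}{D(k)}\,e^{0.6\min(|w|,\,p/4)} .$$
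For |w| ≥ p/4 we have $\Omega=\frac4pe^{0.15p-\delta}|D|\ge|D|$. Using Harnack's inequality for |w| < p/4 and (4) elsewhere, we get
$$|P_f(z)|\lesssim\Omega(w)\qquad(\tfrac12\le\operatorname{Re}z\le n-\tfrac12).\tag{6}$$
This holds for every $f\in W_\ell$.

**Step 2: a contour integral.** Put ρ = (n²−k²)/(kℓₙ) and X = ρx. Steps 2 and 3 show that X is bounded. Assume X ≥ 1, and let r = min(X, p/4).

We may assume x ≤ ℓₙ/2. Otherwise, restrict f to the interval of length ℓₙ centred at x, translate it to [0,ℓₙ], and keep the number M. The new X is at least j. Then only points with |w| ≥ p/4 occur below, and for these (6) follows from (4) alone.

Let Y = r if X ≤ p/4, and let $Y=\sqrt{n^2-k^2}$ otherwise. Let 𝒞 be the path that follows the quarter circle from −r to ir, rises vertically to iY, and then runs horizontally to +∞+iY. Let w₁ = j−½+iY.

Let Q be the Taylor polynomial of f at ℓₙ of degree n−1. Integration by parts gives $P_f=P_0+P_1$, where
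$$P_0(z)=\int_0^{\ell_n}f^{(n)}t^{n-z-1}dt,\qquad P_1(z)=(z)_n\Big(\sum_{m<n}\frac{Q^{(m)}(0)\ell_n^{m-z}}{m!\,(m-z)}+\int_{\ell_n}^\ell ft^{-z-1}dt\Big).$$
Consider the integrals $\frac1{2\pi i}\int P_\nu(z)x^w\,dw/(w)_j$.

- For ν = 0, the integral up the line Re w = −r equals $(f-Q)^{(k)}(x)$, by Mellin inversion. Deform its upper half to follow 𝒞 as far as w₁ and then rise vertically. Deform the lower half symmetrically.
- For ν = 1, the clockwise integral along 𝒞 and its mirror image equals $Q^{(k)}(x)$, by residues, since x < ℓₙ.

On the common part of the two paths we add the integrands and use (6).

On the line Re z = n−½ we have $|P_0|\le2\sqrt{\ell_n}$. We also have $|D|\gtrsim\sqrt{\ell_n}$ there, by the expectation formula for 1/D. Hence |P₁| ≲ |D| on this line. The quotient P₁/D is analytic and bounded to the right of the line, so Phragmén–Lindelöf gives |P₁| ≲ |D| ≤ Ω there.

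Finally, the integral of $1/|(w)_j|$ over the vertical ray from w₁ is $\lesssim|w_1|/|(w_1)_j|$. Altogether,
$$|F(x)|\lesssim\int_{\mathcal C}\frac{\Omega(w)|x^w|}{|(w)_j|}|dw|+|w_1|\frac{\Omega(w_1)|x^{w_1}|}{|(w_1)_j|}.\tag{7}$$

Now $(w)_j=\pm\Gamma(j-w)/\Gamma(-w)$. Stirling's formula holds up to constant factors at distance at least 1 from (−∞,0]. So on 𝒞,
$$\frac{\Omega(w)|x^w|}{|(w)_j|}\lesssim M|w|^{1/2}e^{U(w)+0.6\min(|w|,\,p/4)},\tag{8}$$
where
$$U(w)=\operatorname{Re}\int_0^w\log\Theta,\qquad \Theta=\frac x{\ell_n}\,\frac{(n+z)(n-z)}{z\,(-w)} .$$
Here log Θ is formed from the principal logarithms of the factors.

**Step 3: estimates along 𝒞.** Write Θ = Xq(w)/(−w), so that q(0) = 1. For |w| ≤ p/4,
$$|q'/q|\le\frac1{|j-w|}+\frac1{|k+w|}\le\frac8{3p},\qquad\text{so}\qquad\Big|\int_0^w\log q\Big|\le\frac{|w|}3 .$$
On the arc $-w=re^{-i\theta}$, 0 ≤ θ ≤ π/2, this yields
$$U\le r\cos\theta\log(r/X)-r(\theta\sin\theta+\cos\theta)+r/3 .$$
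Thus U ≤ −2r/3 on the arc, and U(ir) ≤ −1.23r. Along the horizontal ray, the derivative of U is log|Θ|.

*Suppose X ≤ p/4,* so that r = X. For w = r(u+i) with u ≥ 0, we have |1+n/z| ≤ 1+n/k. Hence
$$|\Theta|^2\le\Big|\frac Xj-\frac1{u+i}\Big|^2\le\frac1{16}+\frac1{1+u^2}.$$
So log|Θ| is at most 0.04, −0.28 and −0.66 for u in [0,1], [1,2] and [2,∞), respectively.

The resulting upper bound for (U+0.6|w|)/r is convex on each of these intervals. It is below −0.12 at u = 0, 1, 2, and its slope is at most −0.06 for u > 2. On the arc, U+0.6|w| ≤ −r/15. Therefore U+0.6|w| ≤ −c|w| on all of 𝒞. By (7) and (8), $|F(x)|\lesssim Me^{-cX}$, which forces X ≲ 1.

*Suppose X > p/4,* so that r = p/4 and $Y\ge\sqrt{pn}\ge4r$. On the vertical segment,
$$\frac d{dy}U(iy)=-\arctan\frac{k(Y^2-y^2)}{y(n^2+k^2+y^2)}\le0 .$$
For y ≤ Y/2 the argument of the arctangent is at least 3p/(16y). Integrating gives
$$e^{U(iy)}\le e^{U(ir)}(r/y)^{cp}\qquad(r\le y\le Y).$$

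On the ray w = u+iY, put Δ = |z|²−n² = u(2k+u), so that 0 ≤ Δ ≤ 2u|z|. Then
$$|z^2-n^2|^2=4n^2Y^2+\Delta^2\le4|zw|^2 .$$
Hence |Θ| ≤ 2x/ℓₙ ≤ 1. For u ≥ 2n we also have |Θ| ≤ ½|1+n/z||1−j/w| ≤ ¾.

The ray and the last term of (7) therefore contribute at most a constant times $Me^{0.15p}n^{3/2}(p/n)^{cp/2}e^{U(ir)}$. Adding the arc and the vertical segment,
$$|F(x)|\lesssim Mp^{3/2}e^{0.15p-p/6}=o(M),$$
a contradiction. So X is bounded.

**Step 4: bounded X.** For 0 ≤ m < j put
$$a_m=\frac{f^{(k+m)}(0)}{M\rho^m},\qquad b_m=\frac{(j-1)!\,D(k+m)}{(j-m-1)!\,D(k)\rho^m}.$$
Then b₀ = 1 and
$$\frac{b_{m+1}}{b_m}=\frac{n^2-(k+m+1)^2}{n^2-k^2}\cdot\frac k{k+m+\frac12}.$$
So bₘ ≤ 1, and bₘ → 1 for fixed m. By (2) and (6), $|a_m|\lesssim e^{0.6m}$.

This bound holds throughout $W_\ell$. Apply it with m = j−1 to a function whose (n−1)st derivative at 0 is ≳ n, which exists by (1). Since ρ ≳ 1/n, we get $1/(M\rho^j)\lesssim e^{0.6j}$. Taylor's formula now gives
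$$\frac{F(x)}M=\sum_{m<j}a_m\frac{X^m}{m!}+o(1),\qquad \frac{F'(x)}{M\rho}=\sum_{m<j-1}a_{m+1}\frac{X^m}{m!}+o(1).$$

For fixed m, (5) gives $P_f(k+m)/P_Z(k+m)=a_0+o(1)$. The positive harmonic function d has |∇d(0)| ≤ 0.6, and its second derivatives are O(1/p) for |w| ≤ p/4. Also, $P_Z$ has constant sign on the real diameter of the disc. Hence
$$a_m=(-1)^ma_0e^{-m\,\partial d(0)}+o(1),$$
where ∂ is the derivative along the real axis.

Along a subsequence, X → X₊ and $a_m\to a(-\lambda)^m$ with λ > 0. By dominated convergence,
$$F(x)/M\to ae^{-\lambda X_+},\qquad F'(x)/(M\rho)\to-a\lambda e^{-\lambda X_+}.$$
Since F′(x) = 0, we get a = 0. This contradicts |F(x)| > M.

### Case C: j is constant

Let $g\in W_{\ell_n}$ and fix m ≥ 1. By (3), $\mathbb E\,g^{(n-m)}(\ell_n\beta_{n-m})=O(1)$. Since $\mathbb E|\beta_{n-m}-\frac12|\to0$, induction on m gives, uniformly in g,
$$\|g^{(n-m)}\|=O(n^m),\qquad g^{(n-m)}(\ell_n/2)=o(n^m).$$
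Together with (1), this shows that $M/n^j$ stays between two positive constants. Applied to a translate of f centred at x, it also shows that x < ℓₙ/2.

Pass to a subsequence on which x/n → ξ, $M/n^j\to M_*$, and $f^{(n)}(nt)\to v(t)$ weak* on [0,2/e]. Extend v by zero, so that |v| ≤ 1. Taylor expansion at ℓₙ/2 gives, uniformly for 0 ≤ nt ≤ ℓₙ/2,
$$n^{-m}f^{(n-m)}(nt)=(-1)^m\int_t^\infty\frac{(s-t)^{m-1}}{(m-1)!}v(s)\,ds+o(1).\tag{9}$$
In particular v ≠ 0. Let t₀ = max supp v.

**Claim:** $M_*\ge t_0^j/j!$.

Extend K by zero and put $L(t)=K(t)-(-1)^jt^{j-1}/(j-1)!$. Exactness of μ on polynomials gives
$$L(t)=(-1)^{n-1}\int\frac{(t-s)_+^{n-1}}{(n-1)!}d\mu(s),\qquad|L(t)|\le\frac{Mt^{n-1}}{(n-1)!}.\tag{10}$$
Thus L is exponentially small on [0,n/4].

Apply the optimal formula to $t^z$ with Re z > n, and continue analytically. This gives
$$\frac{H(z)}{z-k}=-\int_0^\infty L(t)t^{z-n}dt\qquad(0<\operatorname{Re}z<k).$$
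So (5) at z = n−m yields
$$\Big|P_f(n-m)\int_0^\infty L(t)t^{-m}dt\Big|\le2M\qquad(j<m\le n/2).$$

Along a subsequence, $n^{1-j}K(nt)\,dt$ converges vaguely on (0,∞) to a measure κ with ‖κ‖ ≤ $M_*$. The measure $\lambda=\kappa-(-1)^jt^{j-1}dt/(j-1)!$ is nonzero, and by (10) it vanishes on (0,¼). Using (2), (9) and (10), we pass to the limit:
$$\Big|\int s^{m-1}v(s)\,ds\cdot\int t^{-m}d\lambda(t)\Big|\le2M_*\qquad(m>j).$$

These products are the moments of the image σ of $s^jv(s)ds\otimes t^{-j-1}d\lambda(t)$ under (s,t) ↦ s/t. The measure σ is finite and compactly supported. Its moments are bounded, so its Cauchy transform is analytic outside the unit disc. Hence supp σ ⊂ [0,1].

Titchmarsh's convolution theorem says that the upper endpoints of the supports of two finite measures add under convolution, when both endpoints are finite. In logarithmic coordinates it gives max supp σ = t₀/min supp λ. Hence λ vanishes on (0,t₀), and $\|\kappa\|\ge t_0^j/j!$. This proves the claim.

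By the claim, (9) and |F(x)| > M,
$$\frac{t_0^j}{j!}\le\Big|\int_\xi^\infty\frac{(s-\xi)^{j-1}}{(j-1)!}v(s)\,ds\Big| .$$
This forces ξ = 0, and v = 1 a.e. or v = −1 a.e. on (0,t₀).

If j ≥ 2, then (9) with m = j−1 contradicts F′(x) = 0.

If j = 1, then eventually x ≤ n/4, so K ≤ −½ on [0,x] by (10). Therefore $|K+1_{[0,x]}|\le|K|$, and
$$|F(x)|=\Big|\int f\,d\mu+\int(K+1_{[0,x]})f^{(n)}\Big|\le M .$$
This last contradiction proves Theorem 1. ∎

## 4. Proof of Theorem 2

### 4.1 The weight

Put $N=n^{2/3}$, τ = log(2n/π) and y = Im z. Let $\gamma(z)=\Gamma(z+1)e^zz^{-z}$. For Re z ≥ 0, Stirling's formula gives
$$|\gamma(z)|\asymp(1+|z|)^{1/2},\qquad|\gamma'(z)/\gamma(z)|\lesssim\log(1+1/|z|).$$
On 0 < Re z < n define
$$S(z)=\frac{\gamma(z)\gamma(n-z)}{\Gamma(n+1-z)E(z)},\qquad V(z)=(1-z)\cdots(n-z)S(z).$$
Then $j!\,S(k)\asymp\sqrt{jk}/E(k)$, and
$$\frac{S'}S(z)=\frac{\Gamma'}{\Gamma}(z+1)+\log\frac{(n-z)\tan(\pi z/2n)}z .\tag{11}$$
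So S extends analytically, without zeros, to −1 < Re z < 2n.

Integrating logarithmic derivatives along the two boundary lines gives
$$V(iy)=\gamma(n-iy)\frac{\gamma(iy)}{\gamma(-iy)}e^{i\theta_0(y)},\qquad S(n+iy)=\gamma(n+iy)e^{i\theta_1(y)}.\tag{12}$$
The phases are real and odd. With u = πy/2n, they satisfy θ₀′ = log(y tanh u) and θ₁′ = log(y coth u). Therefore, for y > 0,
$$1\le y\theta_0''\le2,\qquad\theta_1''\asymp\frac y{(n+y)^2},\qquad|\theta_1'-\tau|\lesssim\frac{y^2}{n^2}.\tag{13}$$
For fixed n, (11) and (12) show that |S(z)| has order $|y|^{\operatorname{Re}z-n+1/2}$ as |y| → ∞. This justifies the contour shifts below.

### 4.2 Upper bound

By cut-off and mollification, it suffices to bound $f^{(k)}(0)$ for smooth f with compact support in [0,∞). Then $P_f(z)=\int_0^\infty f^{(n)}t^{n-z-1}dt$, which decays rapidly on vertical lines. Put J = j+N and
$$h(z)=\frac{S(z)}{(1+z)(J+n-z)^2},\qquad A(y)=\frac{(iy)_nh(iy)}{iy-k},\qquad B(y)=\frac{h(n+iy)}{j+iy}.$$

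Apply Cauchy's formula to $P_fh$ at k, in the strip −½ ≤ Re z ≤ n−½. Express $P_f$ through f on the left line and through $f^{(n)}$ on the right line. Interchange the integrals, and move the lines to Re z = 0 and Re z = n. By (2),
$$(j-1)!\,h(k)\,C_{n,k}\le\|A\|_*+\|B\|_*,\tag{14}$$
where $\|A\|_*$ is the L¹ norm of $s\mapsto\frac1{2\pi}\int A(y)e^{-isy}dy$.

The Carlson–Beurling inequality states that $\|A\|_*^2\lesssim\|A\|_2\|(e^{-iby}A)'\|_2$ for every real b. With b = θ₀′(k), (12) and (13) give
$$|A|+|(e^{-iby}A)'|\lesssim n^{-5/2}\,\frac{1+|\log(|y|/k)|}{k+|y|}.$$
So $\|A\|_*\lesssim n^{-5/2}k^{-1/2}$. Similarly,
$$|B|\lesssim\frac{n^{-1/2}}{(J+|y|)^2(j+|y|)},\qquad|(e^{-i\tau y}B)'|\lesssim|B|\Big(\frac1{j+|y|}+\frac{y^2}{n^2}\Big).$$
Apart from the factor $n^{-1/2}J^{-2}$, the two L² norms are $\lesssim j^{-1/2}$ and $\lesssim j^{-3/2}+J^{3/2}n^{-2}\lesssim j^{-3/2}+j^{3/2}n^{-2}$. Hence
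$$\|B\|_*\lesssim n^{-1/2}J^{-2}\big(1/j+\sqrt j/n\big).$$

Since $(j-1)!\,h(k)\asymp1/(\sqrt{jk}\,J^2E(k))$, (14) gives
$$C_{n,k}\lesssim E(k)\big(j^{1/2}J^2n^{-5/2}+j^{-1/2}+j/n\big).$$
The first term in the bracket is $\lesssim J/n\lesssim j^{-1/2}+j/n$. This proves the upper bound.

### 4.3 Lower bound

Let a be analytic and $O(|y|^{-1})$ on −¼ ≤ Re z ≤ n, and real on the real axis. Put
$$f_a(t)=\frac1{2\pi}\int_{\operatorname{Re}z=-1/4}\frac{a(z)t^z}{-zV(z)}\,dy .$$
Moving the line to Re z = n−½ writes $f_a$ as a polynomial plus a remainder whose mth derivative is $O(t^{n-m-1/2})$ for m ≤ n. The residue at k gives
$$|f_a^{(k)}(0)|=\frac{|a(k)|}{j!\,S(k)}.\tag{15}$$
Moving the lines onto the poles at 0 and n gives $f_a(e^s)=I[g_0](s)$ and $f_a^{(n)}(e^s)=\pm I[g_1](s)$, where
$$I[g](s)=\frac{g(0)}2+\frac i{2\pi}\,\mathrm{p.v.}\!\int g(y)e^{isy}\frac{dy}y,\qquad g_0=\frac{a(iy)}{V(iy)},\qquad g_1=\frac{a(n+iy)}{S(n+iy)}.$$

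Choose
$$a(z)=(1+z)^{1/2}\big(1+(n-z)/N\big)^{3/2}(1+z/n)^{-3}.$$
Then (15) is $\asymp E(k)(j^{-1/2}+j/n)$. It remains to show that $|I[g_\nu]|\lesssim1$ for ν = 0, 1. Put Y₀ = 1 and Y₁ = N.

For $|y|\le Y_\nu$ we have $|g_\nu|\lesssim1$. In these ranges, respectively,
$$|(e^{i\theta_0'(1)y}g_0)'|\lesssim1+|\log|y||,\qquad|(e^{i\tau y}g_1)'|\lesssim1/N .$$
So these parts of the integrals are bounded multiples of sine integrals, plus O(1).

By symmetry it remains to treat $y\ge Y_\nu$. There, (12) and (13) give
$$g_\nu/y=b_\nu e^{-i\theta_\nu},\qquad|b_\nu|+y|b_\nu'|\lesssim\sqrt{\theta_\nu''}.$$
Split the range into dyadic intervals [Y,2Y]. Van der Corput's second derivative test bounds each piece by O(1).

Since $\theta_\nu'$ increases, $|\theta_\nu'-s|\gtrsim Y\theta_\nu''(Y)$ on all but at most three of the intervals. On these, the first derivative test gives the bound $O\big(1/(Y\sqrt{\theta_\nu''(Y)})\big)$. The resulting dyadic sums are
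$$\sum_{Y\ge1}Y^{-1/2}\lesssim1,\qquad\sum_{Y\ge N}(n+Y)Y^{-3/2}\lesssim1 .$$
This proves the two-sided estimate.

### 4.4 The two limits

Put $R=n^{1/3}$. We use the fact that $(1\pm iy/R)^{-2}$ are characteristic functions of probability distributions.

**Fixed j.** By (11), $S(n)/S(k)\sim(2n/\pi)^j$. Write
$$e^{-i\tau y}B(y)/h(n)=\eta(y)/(j+iy).$$
By (12) and (13), η → 1 boundedly and $\|\eta'\|\lesssim1/J+J^2/n^2\to0$. The Carlson–Beurling inequality gives $\|B\|_*/h(n)\to\|1/(j+iy)\|_*=1/j$. The term A contributes $o(n^j)$ to the bound for $C_{n,k}$. So (14) gives the upper asymptotic bound.

For the lower bound take $a(z)=S(n)(1+(n-z)/R)^{-2}$. Then
$$g_1=e^{-i\tau y}(1-iy/R)^{-2}\big(1+O(\min(1,|y|/N))\big).$$
Under I, the main term becomes an average of translates of $I[1]=1_{s<0}$. The error contributes O(R/N). Thus $\|f_a^{(n)}\|\le1+o(1)$. Direct estimation using (12) gives $\|f_a\|\le n^{O(1)}$, so $\|f_a\|^{j/n}\le1+o(1)$. Now (15) gives the matching lower bound.

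**Fixed k.** Write V(z) = V₀(z)Γ(1+z)/Γ(1−z). By (11), V₀′/V₀ = −τ+O(1/N) for |z| ≤ N. By (12), |V₀(iy)| ≳ V₀(0). Take
$$a(z)=V(0)\frac{\sqrt\pi\,\Gamma(1+z)}{\Gamma(\frac12+z)}(1+z/R)^{-2}.$$
Replacing V₀(0)/V₀(iy) by $e^{i\tau y}$ in I[g₀] costs $O(R^{3/2}/N)=o(1)$, uniformly in s. By residues, the function so obtained is
$$\sum_{m\ge0}\frac{(-8nt/\pi)^m}{(2m)!}(1+m/R)^{-2}.$$
This is an average of dilates of $\cos\sqrt{8nt/\pi}$. Thus $\|f_a\|\le1+o(1)$, while $\|f_a^{(n)}\|\le n^{O(1)}$ by (12). The value (15) is asymptotic to
$$\frac{\sqrt\pi\,(2n/\pi)^k}{\Gamma(k+\frac12)}=\frac{(4n/\pi)^k}{(2k-1)!!},$$
which gives the lower bound.

For the upper bound, take any $f_n\in W_\infty$ and put $\varphi_n(s)=f_n(\pi s/2n)$. Since cot u ≤ 1/u, Section 4.2 gives
$$\|\varphi_n^{(m)}\|\lesssim(e/m)^m\asymp4^mm!/(2m)!\qquad(1\le m<n).$$
So every subsequence has a further subsequence converging locally, with all derivatives, to the restriction of an entire function φ. The function φ(ζ²) has exponential type at most 2 and is bounded by 1 on ℝ. Bernstein's inequality for its derivative of order 2k gives
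$$|\varphi^{(k)}(0)|\le\frac{4^kk!}{(2k)!}=\frac{2^k}{(2k-1)!!}.$$
This is the required upper bound. ∎
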